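\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\ddet}{\operatorname{det}_3}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\begin{document}

\title[The spin equation with white noise]{The spin equation with white noise and the Nicolai map}
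\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spin equation on a flat torus with white noise as its right-hand side. Parisi--Sourlas and Cecotti--Girardello predicted that a signed sum over its solutions computes the functional integral of the two-dimensional $N=2$ Wess--Zumino model. We prove this at every coupling, for a class of superpotentials that contains all polynomials of degree at least three in one variable, all nondegenerate homogeneous polynomials of degree at least three, and $D_5,E_6,E_7,E_8$. Almost surely there are finitely many solutions, and their signed count is the Milnor number up to sign. We also prove that the supersymmetric momentum cutoff of Kadoh and Suzuki has a continuum limit without counterterms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The signed number of solutions of an elliptic equation of index zero does not depend on the right-hand side, as long as no solution escapes to infinity. One may therefore average the count over a Gaussian right-hand side. A change of variables turns the average into an integral over all fields, weighted by a Jacobian. This is how physicists pass between moduli problems and supersymmetric field theories. The passage is formal, because a local field theory requires white noise, and the solutions are then distributions.

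In this paper we justify it for the spin equation (or Witten equation) on a flat torus $\T$:
\begin{equation}\label{spde}
\cN(\phi):=2\db\phi+\overline{W'(\phi)}=\xi .
\end{equation}
Here $W$ is a polynomial on $\C^n$ with gradient $W'$, the field $\phi$ takes values in $\C^n$, and $\xi$ is complex white noise. The formula to be proved is
\begin{equation}\label{formal}
\E\sum_{\cN(\phi)=\xi}\sgn(\phi)F(\phi)
=\int F(\phi)\,\det D\cN(\phi)\;e^{-\int_\T(|d\phi|^2+|W'(\phi)|^2)}\,\mathcal D\phi .
\end{equation}
Its right side is the $N=2$ Wess--Zumino, or Landau--Ginzburg, model with the fermions integrated out.

We first recall the history. Nicolai \cite{Ni} observed that supersymmetric theories should admit a transformation to a Gaussian measure. Parisi and Sourlas \cite{PS} and Cecotti and Girardello \cite{CG} identified $\cN$ as such a map, and its degree was interpreted as the Witten index. Getzler \cite{G1,G2} made this rigorous in one dimension, that is, in quantum mechanics. A second order equation with white noise is treated in \cite{ADG}. The change of variables theorems behind these results go back to Ramer \cite{R}. They need a nonlinear term with values in $L^2$ and a Hilbert--Schmidt linearization. For \eqref{spde} both conditions fail, and as far as we know \eqref{formal} has remained formal. The model itself was constructed on a cylinder by Jaffe, Lesniewski and Weitsman \cite{JLW1,JLW2,JL}, who also computed its index; see \cite{J} for several fields. Their method is Hamiltonian and does not produce solutions of \eqref{spde}.

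Formula \eqref{formal} is also a numerical algorithm. Kadoh and Suzuki \cite{KS}, following \cite{BB}, truncate the Fourier series of the fields. This preserves supersymmetry but destroys locality. Their scheme underlies simulations of the conjectured flow from Landau--Ginzburg models to minimal models \cite{KaS,M}. Its continuum limit has been justified only in perturbation theory and for massive models. Nonperturbative finiteness is raised as a problem in \cite{KS}, and the restoration of locality is discussed in \cite{M}.

We solve both problems with the idea that Fan, Jarvis and Ruan \cite{FJR} used to prove compactness for the spin equation without noise. It has two parts. The cross term in $\|\cN(\phi)\|^2$ is the integral of a derivative, so the equation controls $d\phi$ and $W'(\phi)$ separately. Nondegeneracy then bounds the remaining quantities by a power less than one of $|W'(\phi)|$. The first part survives the Fourier truncation exactly. We show that the second is strong enough to absorb the fermion determinant.

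\begin{df}\label{adm}
A polynomial $W$ is \emph{admissible} if there are $C>0$ and $0<\theta<1$ with
\begin{equation}\label{H}
|y|+\sum_{j\ge2}|W^{(j)}(y)|\le C(1+|W'(y)|)^\theta\qquad(y\in\C^n),
\end{equation}
where $W^{(j)}$ is the tensor of $j$th derivatives. We write $d\ge3$ for the degree of $W$. We write $\mu\geq1$ for its number of critical points, counted with multiplicity.
\end{df}

A rescaling, which multiplies $W$ by a constant, lets us assume that $\T=\C/\Gamma$ has area one. Put $e_k(x)=e^{ik\cdot x}$ for $k$ in the dual lattice $\Gamma^*\subset\C$, so that $2\db e_k=ik\,e_k$. Then $\xi=\sum\xi_ke_k$, where the components of the $\xi_k$ are independent with density $\pi^{-1}e^{-|z|^2}$. Fix a basis $\omega_1,\omega_2$ of $\Gamma^*$ and let
\[
\Lambda_N=\{m_1\omega_1+m_2\omega_2:\ |m_1|,|m_2|\le N\}\subset\Gamma^*.
\]
Let $E_N$ be the space of $\C^n$-valued trigonometric polynomials with frequencies in $\Lambda_N$, and let $P_N$ be the orthogonal projection onto it. Thus $P_0$ is the mean. The scheme of \cite{KS} is, up to conventions, the following signed measure on $E_N$:
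\begin{gather*}
\cN_N(\phi)=2\db\phi+P_N\overline{W'(\phi)},\\
d\nu_N^\Xi=\pi^{-\dim_\C E_N}\det\big(D\cN_N(\phi)+\Xi\big)\,e^{-\|\cN_N(\phi)\|^2}\,d\phi .
\end{gather*}
Determinants and traces are real unless marked otherwise. The \emph{source} $\Xi$ is a fixed real-linear operator with $\Xi=P_{N_0}\Xi P_{N_0}$ for some $N_0$, and $N\geq N_0$. The measure is a polynomial in the entries of $\Xi$, and the coefficients give the correlation functions with fermions. We put $\nu_N=\nu_N^0$.

To describe the limit, let $S=(2\db+P_0)^{-1}$. Then $X=S\xi$ is the complex free field. We regard $X$ as a point of a Polish space $\cM$ of distributions equipped with their holomorphic powers up to degree $d$. H\"older functions $v\in\cC^{1/2}$ act on $\cM$ by translation (see Section \ref{sec4}). Following Da Prato and Debussche \cite{DD}, a \emph{solution} of \eqref{spde} is a point $\phi=X+v$ of $\cM$ that satisfies the equation. It is \emph{nondegenerate} if $S\circ D\cN(\phi)$ is invertible on $\cC^{1/2}$. In that case $\sgn(\phi)$ is the Leray--Schauder sign of this operator.

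In the three main theorems, $W$ is any admissible polynomial and $\T$ is any flat torus.

\begin{thm}[\bf Continuum limit]\label{thm1}
For every source $\Xi$ there is a random variable $R^\Xi=R^\Xi(X)$, with finite moments of all orders, such that
\[
\lim_{N\to\infty}\int F\,d\nu_N^\Xi=\E\big[F(X)R^\Xi\big]
\]
for every continuous function $F$ of polynomial growth on $\cM$. It does not depend on the basis $\omega_1,\omega_2$. The limit $\nu$ of the measures $\nu_N$ has total mass $(-1)^n\mu$.
\end{thm}

\begin{thm}[\bf Finiteness and degree]\label{thm2}
Almost surely the set $\cS$ of solutions of \eqref{spde} is finite, every solution is nondegenerate, and
\[
\sum_{\phi\in\cS}\sgn(\phi)=(-1)^n\mu .
\]
Moreover $\E\,\#\cS<\infty$. Let $\cS_N=\{\phi\in E_N:\cN_N(\phi)=P_N\xi\}$. Then almost surely every solution is a limit of points of $\cS_N$ of the same sign, and $\E|\#\cS_N-\#\cS|\to0$.
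\end{thm}

\begin{thm}[\bf Nicolai identity]\label{thm3}
For every bounded Borel function $F$ on $\cM$,
\[
\E\sum_{\phi\in\cS}\sgn(\phi)F(\phi)=\int F\,d\nu,
\qquad
\E\sum_{\phi\in\cS}F(\phi)=\int F\,d|\nu| .
\]
In particular, $\cN$ pushes $\nu$ forward to $(-1)^n\mu$ times the law of white noise. For $W=x^d$ the measure $\nu$ takes both signs, and with positive probability there are more than $d-1$ solutions.
\end{thm}

\begin{rem}
Theorem \ref{thm1} gives the convergence of the smeared correlation functions of the fields, their holomorphic powers and conjugates, and the fermions. No mass term, small coupling or counterterm is needed. Theorem \ref{thm3} describes the limit by a local equation, so the nonlocality of the cutoff disappears.
\end{rem}

\begin{rem}
Condition \eqref{H} fails for $D_{r+1}$ with $r\ge5$ (Example \ref{exADE}), and we do not treat these models. Our constants depend on the torus. We expect $\nu$ to agree with the functional integral of \cite{JLW2} for $n=1$, but we do not prove this.
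\end{rem}

Several tools come from constructive field theory. The stability argument is Nelson's \cite{Ne}, and the use of regularized determinants goes back to Seiler \cite{Se}. The cancellation between the potential and the fermion loop appears, for a spatial cutoff, in \cite{JLW2,JL}. The main new steps are Lemma \ref{top}, which deals with the lack of coercivity of the truncated potential, and the passage from densities to solutions in Section \ref{sec6}.

The paper is arranged as follows. Section \ref{sec2} adapts the estimates of \cite{FJR} to the truncated equation, and Section \ref{sec3} gives examples. Section \ref{sec4} contains the Gaussian and linear analysis. Theorem \ref{thm1} is proved in Section \ref{sec5}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{sec6}.

\section{Superpotentials and the truncated spin equation}\label{sec2}

We write $\|\cdot\|$ for the norm of $L^2(\T)$, $\|\cdot\|_{L^q}$ for norms of random variables, and $\langle k\rangle=1+|k|$. The positive constants $C$ and $c$ may change from line to line. They depend only on $W$, $\Gamma$, the basis and $\Xi$, unless a subscript says otherwise.

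The first lemma is a variant of the inequality in \cite[Section 5]{FJR} that bounds $|y|$ by the gradient.

\begin{lm}\label{qh}
Let $W_0$ be quasi-homogeneous of weight one with an isolated critical point. Let $q_-$ and $q_+$ be the smallest and the largest of the weights $q_i$, and suppose that $q_+<\min(1/2,\,2q_-)$. If $W-W_0$ is a sum of monomials of weight less than one, then $W$ is admissible. A sum of admissible polynomials in disjoint sets of variables is admissible.
\end{lm}

\begin{proof}
Put $\varrho=\sum|y_i|^{1/q_i}$ and $y_i=\varrho^{q_i}y_i'$. The point $y'$ lies in a compact set on which $W_0'\ne0$, and
\[
\varrho^{q_i-1}\partial_iW(y)=\partial_iW_0(y')+o(1)\qquad(\varrho\to\infty).
\]
Hence $|W'(y)|\ge c\varrho^{1-q_+}$ for large $\varrho$. Also $|y|\le C\varrho^{q_+}$, and $|W^{(j)}(y)|\le C\varrho^{1-2q_-}$ for $j\ge2$. So we may take $\theta=\max(q_+,1-2q_-)/(1-q_+)$. The last assertion is immediate.
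\end{proof}

From now on $W$ is admissible. For $\phi\in E_N$ we have
\[
\int\db\phi\cdot P_NW'(\phi)=\int\db\phi\cdot W'(\phi)=\int\db\big(W(\phi)\big)=0.
\]
This is the energy identity of \cite{FJR} in the absence of marked points. It gives
\begin{equation}\label{energy}
\|\cN_N(\phi)\|^2=\|d\phi\|^2+\|P_NW'(\phi)\|^2 .
\end{equation}

\begin{prop}\label{deg}
For $N\geq1$ and $\phi\in E_N$ we have $\|\phi\|_\infty\le C(N+\|\cN_N(\phi)\|)^C$. The map $\cN_N$ is proper and has degree $(-1)^n\mu$.
\end{prop}

\begin{proof}
Write $\phi=y+w$ with $y=P_0\phi$. For $0\le t\le1$ put
\[
\cN^t(\phi)=2\db w+\big(P_0+t(P_N-P_0)\big)\overline{W'(y+tw)} .
\]
The inner product of the two summands is $2\int\db\,W(y+tw)=0$. Therefore
\[
\|\cN^t(\phi)\|^2\ge\|dw\|^2+|P_0W'(y+tw)|^2 .
\]
We have $\|w\|_\infty\le CN\|dw\|$. By Taylor's formula and \eqref{H},
\[
|W'(y)|\le|P_0W'(y+tw)|+C(1+|W'(y)|)^\theta(1+\|w\|_\infty)^d .
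\]
Since $\theta<1$, this bounds $|W'(y)|$, and then $|y|$, by $C(N+\|\cN^t(\phi)\|)^C$. Thus $\cN^t$ is a proper homotopy from $\cN^0$ to $\cN^1=\cN_N$. The map $\cN^0$ is the product of the complex-linear isomorphism $w\mapsto2\db w$ and the map $y\mapsto\overline{W'(y)}$. The latter has degree $(-1)^n\mu$.
\end{proof}

By Sard's theorem, $P_N\xi$ is almost surely a regular value of $\cN_N$. The area formula gives
\begin{equation}\label{area}
\int F\,d\nu_N=\E\sum_{\phi\in\cS_N}\sgn(\phi)F(\phi),\qquad
\int F\,d|\nu_N|=\E\sum_{\phi\in\cS_N}F(\phi),
\end{equation}
where $\sgn(\phi)$ is the sign of $\det D\cN_N(\phi)$. The signs add up to $(-1)^n\mu$.

Very large fields can be discarded. Let
\[
\Omega_N=\{\phi\in E_N:\ \|\cN_N(\phi)\|\le N\log N\}.
\]

\begin{lm}\label{far}
For every $q$, the integral of $(1+\|\phi\|_\infty)^q$ over $E_N\setminus\Omega_N$ with respect to $|\nu_N^\Xi|$ tends to zero.
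\end{lm}

\begin{proof}
Let $N$ be large and $t\ge N\log N$. On the shell $t\le\|\cN_N(\phi)\|\le t+1$ we have $\|\phi\|_\infty\le t^C$. Since $\dim E_N\le CN^2$, the determinant and the volume of the shell are at most $t^{CN^2}$. So the shell contributes at most $t^{C(N^2+q)}e^{-t^2}\le e^{-t^2/2}$. Now sum over $t=N\log N+j$, $j\geq0$.
\end{proof}

\section{Key examples}\label{sec3}

\begin{ex}[\bf Admissible superpotentials]\label{exADE}
Lemma \ref{qh} covers every polynomial of degree at least three in one variable. It covers every homogeneous polynomial of degree at least three with an isolated critical point, for instance the equation of a smooth quintic threefold. It also covers $D_4,D_5,E_6,E_7,E_8$, whose weights are
\[
(\tfrac13,\tfrac13),\quad(\tfrac14,\tfrac38),\quad(\tfrac13,\tfrac14),\quad(\tfrac13,\tfrac29),\quad(\tfrac13,\tfrac15).
\]
For $D_{r+1}=x^r+xy^2$, consider the curve $y^2=-rx^{r-1}$. There $|W'|$ has order $|x|^{(r+1)/2}$, while $|W''|\geq c|x|^{r-2}$. So \eqref{H} fails for $r\ge5$.
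\end{ex}

\begin{ex}[\bf Two discretizations]\label{exdisc}
Let $W=x^d$. Replace $\T$ by a grid with $m$ points and $\db$ by any difference operator. The resulting map is properly homotopic to $\phi\mapsto\overline{W'(\phi)}$, applied at each point. Its degree is $(1-d)^m$, which has no limit. The Fourier truncation has degree $1-d$ because it keeps the identity \eqref{energy}. The price is that the truncated potential is not coercive: $P_NW'(te_{N\omega_1})=0$ for all $t$.
\end{ex}

\begin{ex}[\bf A field of the wrong sign]\label{exsign}
Let $W=x^d$ and $\phi=te_{\omega_1}$, so that $W''(\phi)=\tau e_p$ with $p=(d-2)\omega_1$. Choose $t$ so that $0<|\tau|<|k|$ for all nonzero $k\in\Gamma^*$. The linearization $h\mapsto2\db h+\overline{\tau e_ph}$ preserves the span of $e_k$ and $e_l$ whenever $k+l=-p$. If $k\ne l$, it is complex-linear in the coordinates $(h_k,\bar h_l)$, and its real determinant is
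\[
\big|k\bar l-|\tau|^2\big|^2>0 .
\]
If $k=l$, the determinant is $|k|^2-|\tau|^2>0$. Thus every block has positive determinant, although the degree $1-d$ is negative.
\end{ex}

\section{The free field and the linearized operator}\label{sec4}

\subsection{Powers of the free field}

Let $\cC^a$ be the closure of the trigonometric polynomials in the Besov space $B^a_{\infty,\infty}(\T)$, and put $\cB=\cC^{-1/10}$. We use the following standard facts \cite[Chapter 2]{BCD}. The space $\cC^{1/2}$ is an algebra. Multiplication is continuous from $\cB\times\cC^{1/2}$ to $\cB$, and from $\cB\times H^{1/8}$ to $H^{-1/8}$. The operator $S$ maps $\cB$ to $\cC^{9/10}$. Since $P_N$ has norm $O(\log^2N)$ on $L^\infty$, it follows that
\begin{equation}\label{PS}
P_NS\to S\quad\text{in the norm of operators from $\cB$ to $\cC^{3/4}$.}
\end{equation}

\begin{df}
The space $\cM$ is the closure of the set of families $(\phi^\alpha)_{|\alpha|\le d}$, with $\phi:\T\to\C^n$ smooth, in a product of copies of $\cB$. We put $\|\phi\|_\cM=\sum_\alpha\|\phi^\alpha\|_\cB$.
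\end{df}

For $\phi\in\cM$ the distributions $W^{(j)}(\phi)$ are defined by linearity. The binomial formula defines a continuous action $(\phi,v)\mapsto\phi+v$ of $\cC^{1/2}$ on $\cM$.

The symbol of $S$ is $s(k)=1/(ik)$ for $k\neq0$, and $s(0)=1$. The components of $X_N=P_NX$ are independent. Each has covariance
\[
G_N=\sum_{k\in\Lambda_N}|s(k)|^2e_k,
\]
which is real and even. The law of $X_N$ is invariant under multiplication by $e^{it}$, so its holomorphic powers are already Wick ordered.

Let $g_{j,N}(p)$ be the Fourier coefficients of $G_N^j$. They are nonnegative and increase to limits $g_j(p)$. For $0<\delta\le1/100$ and $0\le j\le d$,
\begin{equation}\label{conv}
g_j(p)\le C_\delta\langle p\rangle^{-2+\delta},\qquad
g_j(p)-g_{j,N}(p)\le C_\delta N^{-\delta}\langle p\rangle^{-2+2\delta}.
\end{equation}
Indeed, $\langle\cdot\rangle^{-2+a}*\langle\cdot\rangle^{-2+b}\le C_{a,b}\langle\cdot\rangle^{-2+a+b}$ on $\Gamma^*$ when $a,b>0$ and $a+b<2$. For the second bound we also use $|s(k)|^2\le CN^{-\delta}\langle k\rangle^{-2+\delta}$ outside $\Lambda_N$.

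We shall use hypercontractivity in this form \cite[Chapter 5]{Jan}: a polynomial $Y$ of degree $m$ in Gaussian variables satisfies $\|Y\|_{L^q}\le q^{m/2}\|Y\|_{L^2}$ for $q\ge2$.

\begin{lm}\label{powers}
Almost surely $X_N$ converges in $\cM$. Its limit, again written $X$, satisfies
\[
\big\|\,\|X^\alpha\|_\cB\big\|_{L^q}\le Cq^d,\qquad
\big\|\,\|X^\alpha-X_N^\alpha\|_\cB\big\|_{L^q}\le Cq^dN^{-c}\qquad(q\ge2).
\]
The second bound also holds for $(X-X_N)^\alpha$ when $\alpha\ne0$.
\end{lm}

\begin{proof}
Take $\delta=1/100$ and $N'>N$. The Fourier coefficients of $X_{N'}^\alpha-X_N^\alpha$ are orthogonal. The variance of the $p$th one is at most $C(g_{|\alpha|}-g_{|\alpha|,N})(p)$. The same is true for $(X_{N'}-X_N)^\alpha$. By \eqref{conv}, the Littlewood--Paley piece at frequency $2^l$ has variance at most $CN^{-\delta}2^{2\delta l}$ at each point.

For $q\ge100$, hypercontractivity and Bernstein's inequality bound the $L^q$ norm of its supremum by $Cq^{d/2}N^{-\delta/2}2^{(\delta+2/q)l}$. This is summable against $2^{-l/10}$. The bound on $X^\alpha$ follows in the same way. The Borel--Cantelli lemma gives almost sure convergence.
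\end{proof}

\subsection{The linearized operator}

Let $U\in\cB$ take values in symmetric matrices. For $1\leq N\le\infty$, with $P_\infty=1$, put
\[
B_N[U]h=P_NS\,\overline{Uh},\qquad T=S\Xi-P_0,\qquad L_N[U]=B_N[U]+T .
\]
The operator $B_N[U]$ is antilinear, and $T$ is a fixed operator of finite rank. For finite $N\ge N_0$ the range of $L_N[U]$ lies in $E_N$, and on $E_N$ we have
\[
S\big(D\cN_N(\phi)+\Xi\big)=1+L_N[W''(\phi)] .
\]
Let $\cI_r$ denote the Schatten classes on the real Hilbert space $H^{1/2}$. Let $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values.

\begin{lm}\label{schatten}
We have
\begin{gather*}
\|B_N[U]\|_{\cI_3}\le C\|U\|_\cB,\qquad
\|B_N[U]-B_\infty[U]\|_{\cI_3}\le CN^{-c}\|U\|_\cB,\\
\|B_N[U]\|_{\cI_2}^2\le C\log(2N)\,\|U\|^2 .
\end{gather*}
\end{lm}

\begin{proof}
Factor $B_\infty[U]$ as $H^{1/2}\to H^{1/8}\to H^{7/8}\to H^{1/2}$. The middle map has norm at most $C\|U\|_\cB$. The two inclusions have singular values $O(i^{-3/16})$, so they are of Schatten class $6$. The last one, followed by $1-P_N$, has norm $O(N^{-c})$ in that class. H\"older's inequality gives the first two bounds. For the third, the sum of the squares of the matrix entries is at most
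\[
C\sum_p|\hat U(p)|^2\sum_{k\in\Lambda_N}\langle k\rangle^{-1}\langle k+p\rangle^{-1},
\]
and the inner sum is $O(\log 2N)$ by Cauchy--Schwarz.
\end{proof}

For $L\in\cI_3$ with eigenvalues $z_i$, the regularized determinant is
\[
\ddet(1+L)=\prod_i(1+z_i)e^{-z_i+z_i^2/2}.
\]
It is continuous on $\cI_3$, and it vanishes exactly when $1+L$ is not invertible \cite[Chapter 9]{Si}.

\begin{lm}\label{det3}
$\log|\ddet(1+L'+L'')|\le C\|L'\|_{\cI_2}^2+C\|L''\|_{\cI_3}^3$.
\end{lm}

\begin{proof}
The function $h(t)=t^3/(1+t)$ is convex and increasing, and
\[
\log|(1+z)e^{-z+z^2/2}|\le Ch(|z|).
\]
Weyl's inequality \cite[Chapter 1]{Si} gives $\sum h(|z_i|)\le\sum h(\sigma_i(L'+L''))$. Now use
\[
\sigma_{2i}(L'+L'')\le\sigma_{2i-1}(L'+L'')\le\sigma_i(L')+\sigma_i(L'')
\]
and $h(a+b)\le8(a^2+b^3)$.
\end{proof}

\subsection{Cancellation of the divergences}

The law of $X_N$ has density
\[
\pi^{-\dim_\C E_N}\det(S|_{E_N})^{-1}\exp\big(-\|d\phi\|^2-|P_0\phi|^2\big).
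\]
By \eqref{energy}, the density of $\nu_N^\Xi$ with respect to this law is
\begin{equation}\label{raw}
R_N(\phi)=\det\big(1+L_N[W''(\phi)]\big)\exp\big(|P_0\phi|^2-\|P_NW'(\phi)\|^2\big).
\end{equation}
Below, a dot between tensors means contraction of all indices.

\begin{lm}\label{formula}
With $U=W''(\phi)$ we have
\begin{equation}\label{ren}
R_N(\phi)=\ddet(1+L_N[U])\exp\big(J_N[U]+|P_0\phi|^2-A_N(\phi)\big),
\end{equation}
where
\[
A_N(\phi)=\|P_NW'(\phi)\|^2-\iint|dG_N(x-y)|^2\,U(x)\cdot\overline{U(y)}\,dx\,dy .
\]
Here $|J_N[U]|\le C(1+\|U\|_{H^{-1/2}}^2)$. There is a function $J_\infty$ such that $J_N[U_N]\to J_\infty[U]$ whenever $U_N\to U$ in $\cB$.
\end{lm}

\begin{proof}
We have $\det(1+L)=\ddet(1+L)\exp(\tr L-\frac12\tr L^2)$. Write $B=B_N[U]$. It is antilinear, so $\tr B=0$ and $\frac12\tr B^2=\operatorname{Re}\tr_\C B^2$.

The kernel of $P_NS$ is $1+\Sigma$, where $\Sigma=-2\partial G_N$ is odd and $|\Sigma|=|dG_N|$. Therefore
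\[
\tr_\C B^2=\iint\big(1+\Sigma-\overline\Sigma-|dG_N|^2\big)(x-y)\;U(x)\cdot\overline{U(y)}\,dx\,dy .
\]
This gives \eqref{ren} with
\[
J_N[U]=\tr T-\tfrac12\tr T^2-\tr(BT)-\sum_{p\in\Lambda_N}b(p)|\hat U(p)|^2,
\]
where $b(0)=1$ and $b(p)=2\operatorname{Re}s(-p)$ for $p\neq0$. The term $\tr(BT)$ involves only a fixed finite set of Fourier coefficients of $U$. Since $|b(p)|\le C\langle p\rangle^{-1}$ and $\cB\subset H^{-1/2}$, the stated properties of $J_N$ follow.
\end{proof}

Both terms of $A_N$ diverge when $\phi=X_N$. The next lemma shows that their difference converges. It also gives a coercive substitute for $A_N$.

\begin{lm}\label{cancel}
There are random variables $A$ and $\tilde A_N$ such that
\begin{equation}\label{rate}
\|A_N(X_N)-A\|_{L^q}+\|\tilde A_N-A\|_{L^q}\le Cq^dN^{-c}\qquad(q\ge2),
\end{equation}
and, for every $\delta>0$,
\begin{equation}\label{lower}
\tilde A_N\ge\|W'(X_N)\|^2-C_\delta N^\delta\sum_{j\ge2}\|W^{(j)}(X_N)\|^2 .
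\end{equation}
\end{lm}

\begin{proof}
Put $Q_j(x,y)=W^{(j)}(X_N(x))\cdot\overline{W^{(j)}(X_N(y))}$ and $G=G_N(x-y)$. Wick's theorem says that
\begin{equation}\label{wick}
Q_j=\sum_{i\ge0}\frac{G^i}{i!}\wick{Q_{j+i}},\qquad
\wick{Q_j}=\sum_{i\ge0}\frac{(-G)^i}{i!}Q_{j+i}.
\end{equation}
The kernel of $P_N$ is $1-\Delta G_N$. Hence
\[
A_N(X_N)=\sum_{j=1}^d\iint a_{j,N}(x-y)\wick{Q_j(x,y)}dx\,dy,
\]
where
\[
a_{j,N}=\frac{G_N^{j-1}}{(j-1)!}(1-\Delta G_N)-\frac{G_N^{j-2}}{(j-2)!}|dG_N|^2
=\frac{G_N^{j-1}}{(j-1)!}-\frac{\Delta(G_N^j)}{j!}.
\]
The term with $|dG_N|^2$ is absent for $j=1$. The last equality is the cancellation. It gives
\[
\hat a_{j,N}(p)=\frac{g_{j-1,N}(p)}{(j-1)!}+\frac{|p|^2g_{j,N}(p)}{j!}.
\]
By \eqref{conv}, these coefficients have limits $\hat a_j(p)$, and
\[
0\le\hat a_{j,N}(p)\le C_\delta\langle p\rangle^\delta,\qquad
|\hat a_j(p)-\hat a_{j,N}(p)|\le C_\delta N^{-\delta}\langle p\rangle^{2\delta}.
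\]
Note that $\hat a_1=1$. Define $\tilde A_N$ like $A_N(X_N)$, but with $a_{1,N}$ replaced by the Dirac measure.

Both $A_N(X_N)$ and $\tilde A_N$ are fixed linear combinations of expressions
\[
Y_N(m)=\sum_pm(p)\wick{\widehat{X_N^\alpha}(p)\,\overline{\widehat{X_N^\beta}(p)}},
\]
with $m=\hat a_{j,N}$ or $m=1$. Put $a=|\alpha|$ and $b=|\beta|$. Summing the squares of the coefficients of the Wick monomials gives, for $N'>N$,
\begin{align*}
\E|Y_N(m)|^2&\le C\sum_p|m(p)|^2g_a(p)g_b(p),\\
\E|Y_{N'}(m)-Y_N(m)|^2&\le C\sum_p|m(p)|^2\big(g_ag_b-g_{a,N}g_{b,N}\big)(p).
\end{align*}
Apply the first bound to $m=\hat a_j-\hat a_{j,N}$ and the second to $m=\hat a_j$, with $\delta=1/100$. By \eqref{conv} both sums are $O(N^{-c})$. So $A_N(X_N)$ and $\tilde A_N$ converge in $L^2$ to the same limit $A$, at a rate $N^{-c}$. Hypercontractivity gives \eqref{rate}.

For \eqref{lower}, undo the Wick ordering with \eqref{wick}. One term is $\|W'(X_N)\|^2$. Every other term is a translation invariant quadratic form in some $W^{(j)}(X_N)$ with $j\ge2$. Its multiplier is bounded by $G_N(0)^i$ or by $G_N(0)^i\sup\hat a_{l,N}$, for some $i,l\le d$. Now $G_N(0)\le C\log 2N$, and $\hat a_{l,N}$ is supported in $\Lambda_{dN}$. So all these multipliers are at most $C_\delta N^\delta$.
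\end{proof}

\section{Stability and the continuum limit}\label{sec5}

Let $\rho_N=R_N(X_N)\mathbf 1_{\Omega_N}(X_N)$. We shall bound the moments of $\rho_N$ uniformly in $N$. The first step is a bound that grows slowly with $N$. By Example \ref{exdisc}, the term $\|P_NW'(\phi)\|^2$ does not control $W'(\phi)$. We recover this control at the points where $\phi$ oscillates little on the scale $1/N$. The other points are rare, and they perturb the fermion operator by an operator of small rank.

\begin{lm}\label{top}
For all $r<\infty$ and $\delta>0$ we have $\|\rho_N\|_{L^r}\le\exp(C_{r,\delta}N^\delta)$.
\end{lm}

\begin{proof}
Each $\Omega_N$ is compact, so we may assume that $N$ is large in terms of $r$ and $\delta$. Put $\lambda=N^\delta$, and let $\phi\in\Omega_N$.

\emph{Step 1: good and bad points.}
Let $K=2dN$, and let $Z=K^{-1}\Gamma/\Gamma$, a grid with $K^2$ points. If a trigonometric polynomial has frequencies in $\Lambda_{K-1}$, its mean over $Z$ equals its integral.

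Fix a smooth function $\chi:\C\to[0,1]$ with $\chi(0)=1$, supported in the parallelogram $\{t_1\omega_1+t_2\omega_2:|t_1|,|t_2|<1\}$. Put $\eta=\sum\chi(k/N)e_k$ and $w=K^{-2}\eta$. Then $\sum_{z\in Z}w(z)=1$. By Poisson summation, $|w(z)|\le C_a(1+N|z|)^{-a}$ for every $a$, where $|z|$ is the distance to $0$ in $\T$. Define
\[
V(x)=\sum_{z\in Z}|w(z)|^{1/d}\,|\phi(x-z)-\phi(x)|\qquad(x\in Z).
\]
For each $x$ this is a seminorm in $\phi$. Minkowski's inequality gives
\begin{equation}\label{Vl2}
\|V\|_{\ell^2(Z)}\le\sum_{z\in Z}|w(z)|^{1/d}K|z|\,\|d\phi\|\le C\|d\phi\| .
\end{equation}
For $1\le j\le d$ we have $\sum_z|w(z)||\phi(x-z)-\phi(x)|^j\le CV(x)^j$. Also
\[
\eta*W'(\phi)(x)=\sum_{z\in Z}w(z)W'(\phi(x-z)).
\]
Taylor's formula and \eqref{H} therefore give
\[
|W'(\phi(x))-\eta*W'(\phi)(x)|\le C(1+|W'(\phi(x))|)^\theta(1+V(x))^d .
\]

Call $x\in Z$ \emph{good} if $V(x)\le\lambda$, and \emph{bad} otherwise. Let $\beta$ be the number of bad points, and write $\Av f=K^{-2}\sum_{x\text{ good}}f(x)$. At a good point, Young's inequality gives $|W'(\phi)|\le2|\eta*W'(\phi)|+C\lambda^C$. Since $\|\eta*W'(\phi)\|\le\|P_NW'(\phi)\|$, we obtain
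\begin{equation}\label{good}
\Av|W'(\phi)|^2\le8\|P_NW'(\phi)\|^2+C\lambda^C .
\end{equation}

\emph{Step 2: the constant mode.}
By \eqref{energy} and \eqref{Vl2}, we have $\beta/K^2\le C\lambda^{-2}\log^2N$ on $\Omega_N$. Hence
\[
|P_0\phi|\le\Av|\phi|+C\lambda^{-1}\log N\,\big(|P_0\phi|+\|\phi-P_0\phi\|\big).
\]
For large $N$ it follows that
\begin{equation}\label{zero}
|P_0\phi|^2\le C\Av|\phi|^2+C\lambda^{-2}\log^2N\,\|\phi-P_0\phi\|^2 .
\end{equation}

\emph{Step 3: the determinant.}
In this step all operators act on $E_N$ with the real $L^2$ inner product. Let $B=B_N[W''(\phi)]$. Conjugation by $i$ takes $1+B+T$ to $1-B+T'$, where $T'=i^{-1}Ti$. So the two operators
\[
Y_+=(1+B+T)^*(1+B+T),\qquad Y_-=(1-B+T')^*(1-B+T')
\]
have the same determinant. With $\epsilon=N^{-2}$, Cauchy--Schwarz gives
\[
\tfrac12(Y_++Y_-)\le(1+\epsilon)\big(1+B^*B+\epsilon^{-1}(T^*T+T'^*T')\big).
\]
The function $\log\det$ is concave on positive matrices, $\dim E_N\le CN^2$, and $T$ has fixed rank. Therefore
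\[
|\det(1+B+T)|^2\le N^C\det(1+B^*B)=N^C\prod_i\big(1+\sigma_i(B)^2\big).
\]

For $h\in E_N$ and $k\in\Lambda_N$ we have the exact formula
\[
\widehat{Bh}(k)=s(k)K^{-2}\sum_{x\in Z}\overline{e_k(x)\,W''(\phi(x))h(x)} .
\]
Split the sum into good and bad points, and write accordingly $B=B'+B''$. Then $B''$ has rank at most $2n\beta$, so $\sigma_{i+2n\beta}(B)\le\sigma_i(B')$. By Proposition \ref{deg}, $\sigma_1(B)\le N^C$. Restriction to $Z$ preserves the mean square on $E_N$, so
\[
\sum_i\sigma_i(B')^2\le C\sum_{k\in\Lambda_N}|s(k)|^2\Av|W''(\phi)|^2\le C\log N\,\Av|W''(\phi)|^2 .
\]
Together these bounds give
\begin{equation}\label{detb}
\log|\det(1+B+T)|\le C\log N\,\big(1+\beta+\Av|W''(\phi)|^2\big).
\end{equation}

\emph{Step 4: integration.}
By \eqref{H} and Young's inequality,
\[
C\log N\,\Av\big(|W''(\phi)|^2+|\phi|^2\big)\le\tfrac18\Av|W'(\phi)|^2+C\lambda^C .
\]
For $\phi\in E_N$ define
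\[
\Phi(\phi)=\|(V-\lambda/2)_+\|_{\ell^2(Z)}+\|\phi-P_0\phi\| .
\]
Then $\beta\le4\lambda^{-2}\Phi^2$. Combining \eqref{raw}, \eqref{good}, \eqref{zero} and \eqref{detb}, we find
\begin{equation}\label{topb}
\log|R_N(\phi)|\le C\lambda^C+C\lambda^{-2}\log^2N\;\Phi(\phi)^2\qquad(\phi\in\Omega_N).
\end{equation}

By \eqref{Vl2}, $\Phi(X_N)$ is a Lipschitz function of the Gaussian vector $P_N\xi$, with a constant independent of $N$. The increment $X_N(x-z)-X_N(x)$ has variance at most $CN^2|z|^2$. So each moment of $V(x)$ is bounded uniformly in $N$, and $K^2\,\E(V(x)-\lambda/2)_+^2\le1$ for large $N$. Also $\E\|X_N\|^2\le C\log N$. Hence $\E\Phi\le C\log N$.

Gaussian concentration \cite{Le} gives $\E\exp\big(c(\Phi-\E\Phi)^2\big)\le C$. The coefficient of $\Phi^2$ in \eqref{topb} tends to zero. Thus $\|\rho_N\|_{L^r}\le\exp(CN^{C\delta})$ for large $N$. The constant $C$ does not depend on $\delta$, so the lemma follows.
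\end{proof}

\begin{prop}\label{stab}
For every $r<\infty$ we have $\sup_N\|\rho_N\|_{L^r}<\infty$.
\end{prop}

\begin{proof}
Write $U_m=W''(X_m)$ and $L_m=L_m[U_m]$. For $1\le m\le N$ put
\[
Y_{m,N}=|A_N(X_N)-\tilde A_m|+\|U_N-U_m\|_\cB+\|L_N-L_m\|_{\cI_3}.
\]
Lemmas \ref{powers}, \ref{schatten} and \ref{cancel} give $\|Y_{m,N}\|_{L^q}\le Cq^dm^{-c}$ for all $q\ge2$. We optimize $q$ in Chebyshev's inequality and find $\epsilon>0$ such that
\begin{equation}\label{tail}
\Prob(Y_{m,N}>1)\le C\exp(-m^\epsilon)\qquad(1\le m\le N).
\end{equation}

Suppose that $Y_{m,N}\le1$. Apply Lemma \ref{det3} with $L'=L_m$ and $L''=L_N-L_m$. With Lemma \ref{schatten} it gives
\[
\log|\ddet(1+L_N)|\le C+C\log(2m)\|U_m\|^2 .
\]
Also $|J_N[U_N]|\le C+C\|U_m\|^2$ and $|P_0X|\le\|X_m\|$. By \eqref{ren} and \eqref{lower},
\[
\log|R_N(X_N)|\le C-\|W'(X_m)\|^2+\|X_m\|^2+C_\delta m^\delta\sum_{j\ge2}\|W^{(j)}(X_m)\|^2 .
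\]
By \eqref{H} and Young's inequality, the right side is at most $C_\delta m^{\delta/(1-\theta)}$. Since $\delta$ is arbitrary, $|\rho_N|\le\exp(Cm^{\epsilon/2})$ on the event $Y_{m,N}\le1$.

Now split according to the least $m\le N$ with $Y_{m,N}\le1$, if there is one. With the convention $Y_{0,N}=\infty$, we get
\[
\E|\rho_N|^r\le\sum_{m=1}^Ne^{Crm^{\epsilon/2}}\,\Prob(Y_{m-1,N}>1)
+\|\rho_N\|_{L^{2r}}^r\,\Prob(Y_{N,N}>1)^{1/2}.
\]
The sum is bounded by \eqref{tail}. The last term is bounded by \eqref{tail} and Lemma \ref{top} with $\delta=\epsilon/2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Put $U=W''(X)$ and
\begin{equation}\label{R}
R^\Xi=\ddet(1+L_\infty[U])\exp\big(J_\infty[U]+|P_0X|^2-A\big).
\end{equation}
The Wick expansions of $U$ and $A$ do not involve the basis $\omega_1,\omega_2$, so neither does $R^\Xi$. By \eqref{ren} and Lemmas \ref{powers}, \ref{schatten} and \ref{cancel}, $R_N(X_N)\to R^\Xi$ in probability.

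By \eqref{energy}, $\E\|\cN_N(X_N)\|^2\le CN^2$, so $\Prob(X_N\in\Omega_N)\to1$. Proposition \ref{stab} now gives
\begin{equation}\label{Lr}
\rho_N\to R^\Xi\quad\text{in }L^r\text{ for every }r<\infty .
\end{equation}
By Lemma \ref{powers}, $F(X_N)\to F(X)$ in $L^2$. By Lemma \ref{far},
\[
\int F\,d\nu_N^\Xi=\E[F(X_N)\rho_N]+o(1).
\]
This proves the convergence. The total mass is given by \eqref{area} and Proposition \ref{deg}.
\end{proof}

\section{Counting the solutions of the spin equation}\label{sec6}

In this section $\Xi=0$ and $R=R^0$. For $\psi\in\cM$ and $1\leq N\le\infty$, define a polynomial map of $\cC^{1/2}$ to itself by
\[
\Psi_N^\psi(v)=v+P_NS\,\overline{W'(\psi+v)}-P_0(\psi+v).
\]
Applying $S$ to \eqref{spde}, we see that $X+v\in\cS$ if and only if $\Psi_\infty^X(v)=0$. Likewise $X_N+v\in\cS_N$ if and only if $\Psi_N^{X_N}(v)=0$.

The derivative of $\Psi_N^\psi$ at $v$ is $1+L_N(\psi+v)$, where we now write $L_N(\phi)=L_N[W''(\phi)]$. The operator $L_N(\phi)$ is compact on $\cC^{1/2}$. The Leray--Schauder sign of $1+L_N(\phi)$ is locally constant where this operator is invertible. For finite $N$ it is the sign of the determinant. By \eqref{PS} and Lemma \ref{powers}, almost surely
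\begin{equation}\label{C1}
\Psi_N^{X_N}\to\Psi_\infty^X\quad\text{with all derivatives, uniformly on bounded sets.}
\end{equation}

\begin{lm}\label{sard}
Almost surely every solution is nondegenerate.
\end{lm}

\begin{proof}
Fix $m\geq1$ and let $\psi=X-X_m\in\cM$. It is independent of $X_m$, being the limit of $X_N-X_m$. The solutions are the points $\psi+u$ with $\Psi(u)=X_m$, where $\Psi=\Psi_\infty^\psi$.

Let $Z_m$ be the set of $u$ such that $\Psi(u)\in E_m$ and the range of $D\Psi(u)$, together with $E_m$, spans $\cC^{1/2}$. Since $D\Psi$ is Fredholm of index zero, $Z_m$ is a smooth separable manifold of the same dimension as $E_m$. At a regular point of $\Psi:Z_m\to E_m$, the operator $D\Psi$ is onto and hence invertible.

For fixed $\psi$, the critical values form a null set by Sard's theorem, and $X_m$ has a density. By Fubini's theorem, almost surely no degenerate solution belongs to $\psi+Z_m$. The exceptional event is the projection of a Borel set, so it is measurable in the completed probability space.

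Finally, each solution belongs to $\psi+Z_m$ for some $m$. Indeed, the range of its linearization is closed and has finite codimension, and $\bigcup E_m$ is dense.
\end{proof}

For a bounded Borel function $F$ on $\cM$, let $n^\pm(F)$ be the sum of $F$ over the nondegenerate solutions of sign $\pm1$. Define $n_N^\pm(F)$ in the same way with $\cS_N$. Suppose that $F\ge0$ is continuous. By the implicit function theorem, $n^\pm(F)$ is a lower semicontinuous function of $X\in\cM$, so it is measurable. By \eqref{C1} and the same theorem, each nondegenerate solution is a limit of points of $\cS_N$ of the same sign. Hence, almost surely,
\begin{equation}\label{lsc}
\liminf_{N\to\infty}n_N^\pm(F)\ge n^\pm(F).
\end{equation}

The next proposition shows that, on average, no solutions are lost in the limit.

\begin{prop}\label{mass}
$\E\,\#\cS=\lim_{N\to\infty}\E\,\#\cS_N=\E|R|$.
\end{prop}

\begin{proof}
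By \eqref{area}, \eqref{Lr} and Lemma \ref{far}, we have $\E\,\#\cS_N\to\E|R|$. By \eqref{lsc} and Fatou's lemma, $\E\,\#\cS\le\E|R|$.

For the opposite inequality, put
\[
\Theta_N(\phi)=\|\phi\|_\cM+\|(1+L_N(\phi))^{-1}\|_{\cC^{1/2}\to\cC^{1/2}}\in(0,\infty].
\]
For $\lambda>0$ let $\cS_{N,\lambda}=\{\phi\in\cS_N:\Theta_N(\phi)\le\lambda\}$.

If $\phi\in\cS_{N,\lambda}$, then
\[
\phi-X_N=P_0\phi-P_NS\,\overline{W'(\phi)}
\]
has norm at most $C\lambda$ in $\cC^{3/4}$. So it lies in a compact subset of $\cC^{1/2}$ that depends only on $\lambda$. Suppose that $\phi+h$ is another point of $\cS_N$, with $\|h\|_{\cC^{1/2}}\le1$. Taylor's formula gives
\[
\|(1+L_N(\phi))h\|_{\cC^{1/2}}\le C\lambda\|h\|_{\cC^{1/2}}^2,
\]
and hence $\|h\|_{\cC^{1/2}}\ge c\lambda^{-2}$. Thus the points of $\cS_{N,\lambda}$ are uniformly separated, and $\#\cS_{N,\lambda}\le C_\lambda$ for every $N$ and every $\xi$.

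By compactness, separation and \eqref{C1}, along subsequences these points converge to distinct solutions. So $\limsup_N\#\cS_{N,\lambda}\le\#\cS$ almost surely. The uniform bound allows us to take expectations:
\begin{equation}\label{tame}
\limsup_{N\to\infty}\E\,\#\cS_{N,\lambda}\le\E\,\#\cS .
\end{equation}

We count the remaining points with \eqref{area}. Almost surely $\Theta_N(X_N)\to\Theta_\infty(X)$ in $(0,\infty]$. By \eqref{Lr} and Lemma \ref{far},
\[
\limsup_{N\to\infty}\E\,\#(\cS_N\setminus\cS_{N,\lambda})
=\limsup_{N\to\infty}|\nu_N|(\Theta_N>\lambda)
\le\E\big[|R|\,\mathbf 1_{\{\Theta_\infty(X)\ge\lambda\}}\big].
\]
If $\Theta_\infty(X)=\infty$, then $1+L_\infty(X)$ has a nonzero kernel in $\cC^{1/2}$. This kernel lies in $\cC^{9/10}\subset H^{1/2}$, so $R=0$ by \eqref{R}. The right side therefore tends to zero as $\lambda\to\infty$. Together with \eqref{tame}, this gives $\E|R|\le\E\,\#\cS$.
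\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Lemma \ref{sard} and Proposition \ref{mass} give nondegeneracy and $\E\,\#\cS<\infty$. The approximation of solutions was shown before \eqref{lsc}.

Let $F:\cM\to[0,1]$ be continuous. The four nonnegative variables $n_N^\pm(F)$ and $n_N^\pm(1-F)$ satisfy \eqref{lsc}. Their sum is $\#\cS_N$, whose mean tends to $\E\,\#\cS$. By Fatou's lemma, the mean of each of the four converges to the mean of its counterpart. The negative part of $n_N^\pm(F)-n^\pm(F)$ tends to zero in $L^1$ by dominated convergence. Hence
\begin{equation}\label{L1}
n_N^\pm(F)\to n^\pm(F)\quad\text{in }L^1 .
\end{equation}
Take $F=1$. The sum of the two limits gives $\E|\#\cS_N-\#\cS|\to0$. By Proposition \ref{deg}, their difference gives $n^+(1)-n^-(1)=(-1)^n\mu$ almost surely.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Let $F$ be bounded and continuous. In \eqref{area}, the right sides converge by \eqref{L1}. The left sides converge to $\E[F(X)R]$ and $\E[F(X)|R|]$, by \eqref{Lr} and Lemma \ref{far}. This proves both identities for such $F$. The monotone class theorem extends them to bounded Borel functions.

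If $F=f\circ\cN$, then $\sum_{\phi\in\cS}\sgn(\phi)F(\phi)=(-1)^n\mu f(\xi)$ by Theorem \ref{thm2}. This identifies the image of $\nu$ under $\cN$.

Finally let $W=x^d$, and let $\phi$ be the field of Example \ref{exsign}. Multiplying over the blocks gives $\ddet(1+L_\infty(\phi))>0$. By Lemma \ref{schatten}, the same holds in a neighbourhood of $\phi$ in $\cM$. By Lemma \ref{powers}, $X-X_m\to0$ in $\cM$ in probability. The field $X_m$ is independent of $X-X_m$ and has full support in $E_m$. So $X$ lies in the given neighbourhood with positive probability, and there $R>0$.

On the other hand, $\E R=1-d<0$. Thus $\nu$ takes both signs, and
\[
\E\,\#\cS=\E|R|>d-1 . \qedhere
\]
\end{proof}

\end{document}
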